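\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\lr#1{\langle #1\rangle}
\def\A{\mathcal A}\def\D{\mathcal D}\def\HH{\mathcal H}\def\DHa{\mathcal{DH}}
\def\OO{\mathcal O}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\GG{\mathbb G}\def\wN{\widetilde N}\def\ov{\overline}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Elliptic orbit categories and log Calabi--Yau surfaces]{Hall algebras of elliptic orbit categories\\ and log Calabi--Yau surfaces}
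\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\D$ be the bounded derived category of an elliptic curve over a finite field. A toric model of a positive Looijenga pair $(\mathsf Y,\mathsf D)$ determines a product $G$ of the shift $[2]$ and inverse spherical twists. We prove that the Hall algebra of the orbit category $\D/G$, defined through the derived Hall numbers of $\D$, is isomorphic to the algebra of universally Laurent elements in the $2$-periodic derived Hall algebra. Moreover, it maps onto the quantized coordinate ring of $\mathsf Y\setminus\mathsf D$, and semistable objects provide a basis of this ring.
\end{abstract}

\maketitle

\section{Introduction}
The theorems of Ringel \cite{Ri} and Green \cite{Gr} produce one half of a quantum group from a hereditary abelian category. The search for the other half led to the lattice algebras of Kapranov \cite{Ka}, the derived Hall algebras of To\"en \cite{To} and Xiao--Xu \cite{XX}, their odd periodic version \cite{XC}, and Bridgeland's Hall algebras of complexes \cite{Br}. Zhang \cite{Z1,Z2} observed that the derived Hall numbers of $D^b(\A)$ suffice to define Hall algebras for all the orbit categories $D^b(\A)/[m]$ of a hereditary category $\A$. Other constructions now cover root categories \cite{CLR}, odd Calabi--Yau categories \cite{GH} and general Hom-finite triangulated categories \cite{HT}.

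Much less is known about which algebras these constructions realize. Suppose that $\A$ is the category of coherent sheaves on an elliptic curve. The spherical part of its $2$-periodic Hall algebra is the elliptic Hall algebra of Burban--Schiffmann \cite{BS}. By Schiffmann--Vasserot \cite{SV}, it maps onto quantizations of the torus $(\C^\times)^2$ and of its symmetric powers. But $D^b(\A)$ has many autoequivalences besides the shifts, and the torus is only the simplest log Calabi--Yau surface. The affine ones with maximal boundary are interiors of positive Looijenga pairs \cite{GHK}. They include affine cubic surfaces, rank two cluster varieties and del Pezzo surfaces with a nodal anticanonical curve removed. Quantizations of such surfaces have been obtained from Hecke algebras \cite{EOR}, cluster theory \cite{BZ,FG} and curve counting \cite{Bo}.

In this paper, we show that all these surfaces come from orbit categories of one elliptic curve. To a toric model of a positive Looijenga pair we attach an autoequivalence $G$, a Hall algebra $\DHa_G$ with a basis indexed by the objects of $D^b(\A)/G$, and finitely many dilogarithm series in the $2$-periodic Hall algebra $\DHa_2$. Our main result, Theorem \ref{main}, identifies $\DHa_G$ with the subalgebra of those elements of $\DHa_2$ that remain finite sums after conjugation by each of these series. Thus $\DHa_G$ is an upper bound in the sense of \cite{BFZ}, with $\DHa_2$ in the place of the torus. Theorem \ref{onto} then gives a surjection from $\DHa_G$ onto the quantized coordinate ring of the surface. Both results hold over every finite field and for every position of the blown-up points.

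The closest earlier results realize acyclic quantum cluster algebras by Hall algebras attached to their quivers \cite{DXZ,FZ}. Here no acyclicity is required, and the category is built from the monodromy of the surface. Several ideas are borrowed. The partial twists of Section 4 are modelled on the shift homomorphisms of Finkelberg--Tsymbaliuk \cite{FT}. Conjugation by dilogarithms in elliptic Hall algebras and skein algebras appears in \cite{GM,SS}. The integration map goes back to Reineke \cite{Re}. The cutting of polygons in Section 5 is that of Symington \cite{Sy}, and the limit taken there imitates the wave operators of scattering theory.

As in \cite{Z2}, our Hall algebras are defined by the derived Hall numbers of $D^b(\A)$. The definition is formal and serves here as a tool. We expect it to agree with the count of triangles in \cite{GH} for all $G$, but we neither prove nor use this.

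Section 2 collects facts on derived Hall algebras, phases and Looijenga pairs. Section 3 defines $\DHa_G$ and describes $\DHa_2$. In Section 4, we construct an endomorphism of the derived Hall algebra which is the identity in low degrees and a spherical twist in high degrees. The main theorem is proved in Section 5 and applied to surfaces in Section 6.

Throughout, $E$ is an elliptic curve over $\mathbb F_q$ with a rational point $p$, and $v=\sqrt q$. We put $\A=\operatorname{Coh}E$, $\D=D^b(\A)$ and $S=\OO_p$. The class of $X\in\D$ is $\hat X=(\rk X,\deg X)\in\Z^2$. The Euler form is $\lr{(r,d),(r',d')}=rd'-dr'$, and we abbreviate $\lr{\hat X,\hat Y}$ to $\lr{X,Y}$. Algebras and surfaces are defined over $\C$.

\section{Preliminaries}
\subsection{Derived Hall algebras}
The twisted \emph{derived Hall algebra} $\DHa$ has a basis $\{u_X\}$ indexed by the isomorphism classes of $\D$, with
$$u_Xu_Y=v^{\lr{X,Y}}\sum_{[Z]}\frac{|\Ext^1(X,Y)_Z|}{\prod_{i\ge0}|\Hom(X[i],Y)|^{(-1)^i}}\,u_Z .$$
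Here $\Ext^1(X,Y)_Z$ is the set of extensions with middle term $Z$. The $u_M$ with $M\in\A$ span the Ringel--Hall algebra $\HH$. For $x\in\HH$, we write $x[n]$ for its shift. Define
$$\Delta(u_L)=\sum_{B\subseteq L}v^{\lr{L/B,B}}u_{L/B}\otimes u_B,\qquad (u_M,u_N)=\delta_{[M],[N]}|\Aut M|,$$
and write $\Delta(x)=\sum x_{(1)}\otimes x_{(2)}$. The Euler form is skew-symmetric. So Green's theorem says that $\Delta$ is an algebra homomorphism into the completed, untwisted tensor square of $\HH$ (see \cite{Gr,BS}). It is coassociative, and $(x,yz)=\sum(x_{(1)},y)(x_{(2)},z)$.

By \cite[Proposition 7.1]{To}, $\DHa$ is generated by the subalgebras $\HH[n]$ with the defining relations
\begin{align}
y[n+1]\,x[n]&=\sum(x_{(2)},y_{(1)})\,x_{(1)}[n]\,y_{(2)}[n+1],\label{near}\\
y[n']\,x[n]&=x[n]\,y[n']\qquad(n'\ge n+2).\label{far}
\end{align}
For $x=u_N$ and $y=u_M$, the right side of \eqref{near} is a finite sum over the morphisms $M\to N$. A morphism with kernel $K$, image $I$ and cokernel $C$ contributes $v^{\lr{C,I}+\lr{I,K}}u_{C[n]}u_{K[n+1]}$.

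\subsection{Phases}
We refer to \cite{BS} for the facts about $\D$ recalled here. Let $\wN$ be the universal cover of $\R^2\setminus\{0\}$. A point above $(r,d)$ has a \emph{phase} $t\in\R$, with $-d+r\sqrt{-1}\in\R_{>0}\exp(\pi t\sqrt{-1})$. Semistable sheaves have phases in $(0,1]$, torsion sheaves have phase $1$, and the shift adds $1$. Thus the class of a semistable object lifts to $\wN$, and every lattice point of $\wN$ arises in this way.

Every object is a direct sum of semistable ones. For an interval $I$, let $\D_I$ consist of the objects whose semistable summands have phases in $I$. It is closed under extensions, so it spans a subalgebra $\DHa_I$. If all phases of $X$ are smaller than all phases of $Y$, then $\Ext^{i}(X,Y)=0$ for $i\ge1$ by Serre duality, and
\begin{equation}\label{ordered}
u_Xu_Y=v^{-\lr{X,Y}}u_{X\oplus Y}.
\end{equation}
Hence multiplication identifies $\DHa_{I'}\otimes\DHa_{I''}$ with $\DHa_I$ whenever $I$ is cut into a lower part $I'$ and an upper part $I''$.

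Let $\GG$ be the group generated by the shift $\Sigma=[1]$ and the spherical twists along $\OO_E$ and $S$. The last of these is $X\mapsto X(p)$. The group $\GG$ preserves semistability. It acts on $\wN$ by lifts of elements of $SL_2(\Z)$, transitively on the primitive lattice points. In particular, it acts on phases by increasing homeomorphisms commuting with $t\mapsto t+1$.

A \emph{monomial automorphism} of $\DHa$ is one of the form $u_X\mapsto\kappa(\hat X)u_{gX}$, where $g\in\GG$ and $\kappa:\Z^2\to\C^\times$ is a character. It acts on $\D$, on $\wN$ and on phases through $g$.

A \emph{gauge} is a function $\|\cdot\|:\wN\to\R_{>0}$ which is positively homogeneous, piecewise linear and locally convex. The \emph{order} $\ord u_X$ is the sum of the gauges of the lifted classes of the indecomposable summands of $X$. This grades $\DHa$ as a vector space. The order of an element is the largest order of its terms.

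\begin{lemma}\label{order}
For every gauge, $\ord(xy)\le\ord x+\ord y$.
\end{lemma}
\begin{proof}
Let $Y\to Z\to X$ be a triangle. For a vector $\xi$ of phase $\sigma$, let $k_\xi(x)$ be $\lr{\xi,x}$ in phases $>\sigma$ and $0$ elsewhere. On a bounded range of phases, the gauge is the sum of a linear function and finitely many functions $k_\xi$, one for each corner. Linear functions are additive on triangles, so it suffices to treat $k_\xi$.

Consider the $t$-structure with heart $\D_{(\sigma,\sigma+1]}$. Its long exact sequence gives $\hat Z_{>\sigma}=\hat X_{>\sigma}+\hat Y_{>\sigma}-\hat K$, where $K$ is the image of $H^0X\to H^1Y$. Since $K$ lies in the heart, $\lr{\xi,\hat K}\ge0$.
\end{proof}

\subsection{Looijenga pairs}
A \emph{Looijenga pair} $(\mathsf Y,\mathsf D)$ is a smooth projective rational surface with a singular nodal anticanonical curve. After blowing up nodes of $\mathsf D$, which does not change $\mathsf Y\setminus\mathsf D$, it is a blow-up of a smooth toric surface at smooth points of the boundary \cite[Proposition 1.3]{GHK}.

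Such a toric model is recorded by a \emph{datum} $\mathbf f=(f_e)_{e\in\Lambda}$. Here $\Lambda$ is a finite set of primitive vectors indexing the boundary components $\mathsf D_e$, so that the character $z^x$ has a pole of order $\lr{x,e}$ along $\mathsf D_e$. The polynomial $f_e\in\C[w]$ has constant term $1$, and the points blown up on $\mathsf D_e$ are the zeros of $f_e(z^e)$. Put $\ell_e=\deg f_e\ge0$.

The pair is \emph{positive} if some divisor $\sum a_e\mathsf D_e$ with all $a_e>0$ meets every $\mathsf D_e$ positively. This holds whenever $\mathsf Y\setminus\mathsf D$ is affine \cite[Section 6]{GHK}. On the toric surface, the corresponding intersection number is larger by $\ell_ea_e$. So positivity gives the following condition, which is all that we use.

\begin{definition}\label{positive}
A datum is \emph{positive} if there are real numbers $a_e>0$ such that
$$P=\{x\in\R^2\mid\lr{x,e}\le a_e\text{ for all }e\in\Lambda\}$$
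is a bounded polygon which has, for each $e$, an edge of lattice length $>\ell_ea_e$ on the line $\lr{x,e}=a_e$.
\end{definition}

This condition on the $a_e$ is open, so we always take their ratios to be irrational. Then no nonzero lattice point lies on the ray through a vertex of $P$.

Let $\mathbb T_v$ be the quantum torus with basis $\{z^x\}_{x\in\Z^2}$ and product $z^xz^y=v^{-\lr{x,y}}z^{x+y}$. Put $f^{[h]}(w)=\prod_{j=1}^hf(v^{2j-1}w)$.

\begin{definition}
The \emph{quantized coordinate ring} $\OO_v(\mathbf f)$ consists of the $a\in\mathbb T_v$ such that, for all $e\in\Lambda$ and $h>0$, the part of $a$ supported on the line $\lr{x,e}=h$ lies in $\mathbb T_v\,f_e^{[h]}(z^e)$.
\end{definition}

These are the Laurent conditions of quantum cluster theory \cite{BZ,FG}. For $v=1$ they say that $a$ is regular along the exceptional curves, so they define the ring of regular functions on $\mathsf Y\setminus\mathsf D$.

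\section{Hall algebras of orbit categories}
Call a monomial automorphism $G$ \emph{expanding} if $Gt>t$ for every phase $t$. Then $G^nt\to\pm\infty$ as $n\to\pm\infty$. The orbit category $\D/G$ is Hom-finite, and it is triangulated by \cite{Ke}. Its isomorphism classes correspond to those of $\D_{(t,Gt]}$, for any $t$.

\begin{definition}
For $G$ expanding, the \emph{Hall algebra} $\DHa_G$ is the quotient of $\DHa$ by the linear span of all $xy-yG(x)$, with the product
$$\ov x*\ov y=\ov{G^n(x)\,y}\qquad(n\gg0).$$
We write $\DHa_2$ for $\DHa_{\Sigma^2}$.
\end{definition}

\begin{proposition}\label{basis}
The product is well defined and associative. For every $t$, the map $\DHa_{(t,Gt]}\to\DHa_G$ is bijective. For a $G$-invariant gauge, the resulting projection $\pi_t:\DHa\to\DHa_{(t,Gt]}$ does not raise the order.
\end{proposition}
\begin{proof}
For large $n$, the element $G^n(x)$ commutes with $y$ by \eqref{far}. Hence $\ov{G^n(x)y}=\ov{yG^{n+1}(x)}=\ov{G^{n+1}(x)y}$. For the same reason,
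$$\ov{G^n(x_1x_2)y}=\ov{G^n(x_2G(x_1))y},\qquad \ov{G^n(x)y_1y_2}=\ov{G^n(x)y_2G(y_1)}.$$
So the product is well defined. Both bracketings of $\ov x*\ov y*\ov z$ give the class of $G^{n+n'}(x)G^{n'}(y)z$ with $n,n'\gg0$.

For $a\le a'\le Ga$, define the \emph{rotation}
$$\rho_{a,a'}:\DHa_{>a}\to\DHa_{>a'},\qquad x'x''\mapsto x''G(x')\quad(x'\in\DHa_{(a,a']},\ x''\in\DHa_{>a'}).$$
It preserves classes in $\DHa_G$ and is the identity on $\DHa_{>a'}$. Cutting into three factors shows that $\rho_{a',a''}\rho_{a,a'}=\rho_{a,a''}$ if $a''\le Ga$. So composition defines $\rho_{a,b}$ for all $a\le b$. It maps $\DHa_{(a,Gb]}$ into $\DHa_{(b,Gb]}$. By \eqref{ordered}, it restricts to a bijection $\DHa_{(a,Ga]}\to\DHa_{(b,Gb]}$ which matches the bases up to scalars.

For $x\in\DHa_{(a,Gb]}$ with $a\le t\le b$, let $\pi_t(x)$ be the element of $\DHa_{(t,Gt]}$ with $\rho_{t,b}\pi_t(x)=\rho_{a,b}(x)$. It does not depend on $a$ or $b$. The map $\pi=\pi_t$ is a projection which preserves classes. By Lemma \ref{order}, it does not raise the order.

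It remains to prove that $\pi(xy)=\pi(yG(x))$ for $x\in\DHa_{(a,b]}$ and $y\in\DHa_{>a}$. We use induction on the least $n$ with $G^na\ge b$. Put $a'=Ga$. By linearity, let $y=y'y''$ with $y'\in\DHa_{(a,a']}$ and $y''\in\DHa_{>a'}$.

If $x\in\DHa_{(a,a']}$, then $\rho_{a,a'}$ sends both $xy$ and $yG(x)$ to $y''G(x)G(y')$. This settles the case $n\le1$. The elements $x$ for which the identity holds for all $y$ form a subalgebra, so we may now assume $x\in\DHa_{(a',b]}$. Write $xy'=\sum y_ix_i$ with $y_i\in\DHa_{(a,a']}$ and $x_i\in\DHa_{(a',b]}$. By the first case and the induction hypothesis,
\begin{align*}
\pi(xy)&=\sum\pi\big(x_iy''G(y_i)\big)=\sum\pi\big(y''G(y_i)G(x_i)\big)\\
&=\pi\big(y''G(x)G(y')\big)=\pi\big(yG(x)\big).\qedhere
\end{align*}
\end{proof}

Thus $\DHa_G$ has a basis indexed by the isomorphism classes of $\D/G$. A $G$-invariant gauge defines an order on $\DHa_G$, independent of $t$. It is also clear that an algebra endomorphism $\Phi$ of $\DHa$ with $\Phi G=G'\Phi$ induces an algebra homomorphism $\DHa_G\to\DHa_{G'}$.

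We now describe $\DHa_2$. It is $\Z^2$-graded, and $\GG$ acts on it. For $x,y\in\HH$, put $x^+=\ov{x}$, $y^-=\ov{y[1]}$ and $\beta(x\otimes y)=\ov{x\,y[1]}$. The map $\beta:\HH\otimes\HH\to\DHa_2$ is bijective by Proposition \ref{basis}. Define
$$J(x\otimes y)=\sum(x_{(2)},y_{(1)})\,x_{(1)}\otimes y_{(2)},\qquad J'(x\otimes y)=\sum(x_{(1)},y_{(2)})\,x_{(2)}\otimes y_{(1)}.$$

\begin{proposition}\label{double}
The maps $x\mapsto x^+$ and $y\mapsto y^-$ are algebra homomorphisms, $J$ is invertible, and $y^-*x^+=\beta J(x\otimes y)$. The algebra $\DHa_2$ is generated by $\HH^+$ and $\HH^-$ with the defining relations
\begin{equation}\label{cross}
\sum(x_{(2)},y_{(1)})\,x_{(1)}^+*y_{(2)}^-=\sum(x_{(1)},y_{(2)})\,y_{(1)}^-*x_{(2)}^+ .
\end{equation}
\end{proposition}
\begin{proof}
If $i\ge j+2$, then $\ov{x[i]y[j]}=\ov{y[j]x[i]}=\ov{x[i-2]y[j]}$. This shows that the two maps are homomorphisms. Together with \eqref{near}, it gives
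$$y^-*x^+=\ov{y[1]x}=\beta J(x\otimes y),\qquad x^+*y^-=\ov{x[2]y[1]}=\beta J'(x\otimes y).$$
Apart from $u_N\otimes u_M$, each term of $J(u_N\otimes u_M)$ has $N$ replaced by a proper quotient. This lowers the pair (rank, length of the torsion part) lexicographically. So $J$ is unitriangular and invertible.

By coassociativity $JJ'=J'J$, which is \eqref{cross}. Since $J$ is invertible, these relations rewrite every $x^+*y^-$ as an element of $\HH^-*\HH^+$. As multiplication $\HH^-\otimes\HH^+\to\DHa_2$ is bijective, they are defining relations.
\end{proof}

\begin{remark}
Thus $\DHa_2$ is the Drinfeld double of $\HH$. By \cite{Z1}, it is the $2$-periodic extended derived Hall algebra with its central $K$-elements set equal to $1$; see also \cite{CLR,GH}. For $G=\Sigma^m$ with $m\ge3$, the same computation gives the relations of \cite[Proposition 5.1]{Z2} with $K=1$.
\end{remark}

\begin{proposition}\label{integral}
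There is an algebra homomorphism $\int:\DHa_2\to\mathbb T_v$ such that $\int\ov{u_X}=z^{\hat X}$ whenever $X\in g\A$ for some $g\in\GG$. If a gauge is pulled back from $\R^2$, then every exponent $x$ of $\int a$ satisfies $\|x\|\le\ord a$.
\end{proposition}
\begin{proof}
The coefficients of $u_Mu_N$ add up to $v^{-\lr{M,N}}$. So $u_M^\pm\mapsto z^{\pm\hat M}$ defines homomorphisms on $\HH^\pm$. Take $x=u_N$ and $y=u_M$ in \eqref{cross}. On the left, a morphism $M\to N$ contributes
$$v^{\lr{C,I}+\lr{I,K}}z^{\hat C}z^{-\hat K}=v^{\lr{N,M}}z^{\hat N-\hat M}.$$
Similarly, each morphism $N\to M$ contributes $v^{\lr{M,N}}z^{\hat N-\hat M}$ on the right. The two sums agree because $|\Hom(M,N)|=q^{\lr{M,N}}|\Hom(N,M)|$ by Serre duality. This defines $\int$.

An object $X\in g\A$ is a sum $X'\oplus X''$ with $X'\in\A[n]$ and $X''\in\A[n+1]$. The map $g(\HH)\to\DHa_2$ is multiplicative, so $\ov{u_X}=v^{\lr{X',X''}}\ov{u_{X'}}*\ov{u_{X''}}$. Hence $\int\ov{u_X}=z^{\hat X}$.

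By Lemma \ref{order} and \eqref{near}, neither $J$ nor its inverse raises the order. So $a$ is a combination of products $u_M^-*u_N^+$ with $\ord u_N+\ord u_{M[1]}\le\ord a$. The last claim follows by convexity.
\end{proof}

\section{Partial spherical twists}
In this section $e=\hat S=(0,1)$, so that $\lr{\hat X,e}=\rk X$. For $m\in\C^\times$, define $\chi_m:\HH\to\C$ by $\chi_m(u_{S^k})=m^kv^{k^2}$ for $k\ge0$, and by zero on all other basis elements. The coefficient of $u_{S^{a+b}}$ in $u_{S^a}u_{S^b}$ is $q^{-ab}$, and subobjects and quotients of $S^k$ are again powers of $S$. Hence $\chi_m$ is a character.

By Green's theorem,
$$L_m=(\chi_m\otimes1)\Delta\quad\text{and}\quad R_m=(1\otimes\chi_m)\Delta$$
are algebra endomorphisms of $\HH$; the sums involved are finite. The map $R_m$ is bijective, since $R_m-1$ shortens the torsion part. The map $L_m$ is injective, since $L_m-1$ lowers the degree. Let $T_m$ be the monomial automorphism $u_X\mapsto m^{\rk X}u_{X(p)}$. For all values of the parameters, $R$ commutes with $L$, and $T$ commutes with both.

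\begin{lemma}\label{key}
For $x,y\in\HH$, we have $(R_mx,\,L_{1/m}T_my)=(L_mx,\,R_{1/m}y)$.
\end{lemma}
\begin{proof}
Let $x=u_X$ and $y=u_Y$. Both sides vanish unless $X$ and $Y$ have the same rank $h$. Put $d=\deg X-\deg Y$.

The left side is a sum over the morphisms $\psi:X\to Y(p)$ with kernel $S^a$ and cokernel $S^k$ for some $a,k$. Here $a-k=d-h$, and $\psi$ contributes
$$m^{h+a-k}v^{h(a-k)+a^2+k^2}=m^dv^{d(d-h)}q^{ak}.$$
The right side is a sum over the morphisms $\varphi:Y\to X$ with kernel $S^b$ and cokernel $S^j$. Here $j-b=d$, and $\varphi$ contributes
$$m^{j-b}v^{h(b-j)+j^2+b^2}=m^dv^{d(d-h)}q^{jb}.$$
So we must prove $\sum_\varphi q^{jb}=\sum_\psi q^{ak}$. Let $s$ be the canonical section of $\OO_E(p)$. We claim that both sums count the pairs $(\varphi,\psi)$ with $\psi\varphi=s$ and $\varphi(p)\psi=s$.

In such a pair, the kernel and cokernel of $\varphi$ are killed by $s$, so they are powers of $S$. Conversely, fix $\varphi$ with kernel $S^b$ and cokernel $S^j$. If a partner $\psi$ exists, then the partners form a torsor under $\Hom(\coker\varphi,\ker\varphi(p))$, which has $q^{jb}$ elements.

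To construct one, take $\psi=s\varphi^{-1}$ away from $p$. At $p$, identify $s$ with a uniformizer $\varpi$. Lift a basis of $\coker\varphi$ to elements $x_1,\dots,x_j$ of the stalk $X_p$, and write $\varpi x_i=\varphi(y_i)$. The module $X_p$ is obtained from $\varphi(Y_p)$ by adjoining the $x_i$ with exactly these relations. So $\psi(\varphi(y))=\varpi y$ and $\psi(x_i)=y_i$ define a partner at $p$. It agrees with $s\varphi^{-1}$ at the generic point, so the two definitions glue.

The number of pairs is therefore $\sum_\varphi q^{jb}$. The same argument, applied to $\psi$ and its partner $\varphi(p)$, gives $\sum_\psi q^{ak}$.
\end{proof}

\begin{theorem}\label{partial}
There is an algebra endomorphism $\alpha_m$ of $\DHa$ such that, for $x\in\HH$,
$$\alpha_m(x[n])=\begin{cases}x[n]& n\le-2,\\ (R_mx)[-1]& n=-1,\\ L_{1/m}T_mx& n=0,\\ T_m(x[n])& n\ge1.\end{cases}$$
\end{theorem}
\begin{proof}
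Each $\HH[n]$ is mapped homomorphically to itself, so only \eqref{near} has to be checked. This is clear for $n\le-3$ and $n\ge1$. For $n=-2$ it follows from $\Delta R_m=(1\otimes R_m)\Delta$. For $n=0$ it follows from $\Delta L_{1/m}=(L_{1/m}\otimes1)\Delta$, since $T_m$ is an automorphism of $\DHa$.

Let $n=-1$. We have $\Delta T_m=(T_m\otimes T_m)\Delta$ and $\chi_{1/m}T_m=\chi_{1/m}$. Hence the images of the two sides of \eqref{near} are
$$\sum(R_mx_{(2)},L_{1/m}T_my_{(1)})\,x_{(1)}[-1]\,T_my_{(2)}$$
and
$$\sum(L_mx_{(2)},R_{1/m}y_{(1)})\,x_{(1)}[-1]\,T_my_{(2)}.$$
They are equal by Lemma \ref{key}.
\end{proof}

Complete our $\Z^2$-graded algebras by allowing infinite sums supported on finitely many rays $x+\Z_{\ge0}e$. The \emph{dilogarithm series}
$$\Psi_m=\sum_{k\ge0}\frac{m^kv^{k^2}}{|GL_k(\mathbb F_q)|}\,u_{S^k}$$
is invertible and satisfies $(x,\Psi_m)=\chi_m(x)$, so it is group-like. The two sides of Lemma \ref{key} are the pairings of $x$ with the two sides of
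\begin{equation}\label{conj}
\alpha_m(y)\,\Psi_m=\Psi_m\,R_{1/m}(y)\qquad(y\in\HH),
\end{equation}
which therefore holds.

For $f=\prod_{j=1}^\ell(1+m_jw)$, let $\alpha_f$, $T_f$ and $\Psi_f$ be the products of the $\alpha_{m_j}$, the $T_{m_j}$ and the $\Psi_{m_j}$. Put $\HH_f=\alpha_f(\HH)$. On $\wN$, the map $T_f$ is the lift of $x\mapsto x+\ell\lr{x,e}e$ which fixes the integer phases. It satisfies $T_ft\ge t$.

\begin{lemma}\label{props}
$(1)$ Let $X$ be semistable of phase $t$. Then $\alpha_f(u_X)=u_X$ for $t<0$, and $\alpha_f(u_X)=T_f(u_X)$ for $t>1$. For $t=0$ or $1$, it is $u_X=T_f(u_X)$ plus terms in $\DHa_{\{t\}}$ of smaller length. For $0<t<1$, it is a combination of $u_Y$ with $X\subseteq Y\subseteq X(\ell p)$ and $Y\in\D_{[t,T_ft]}$, whose extreme terms are $u_X$ and $T_f(u_X)$.

$(2)$ We have $\alpha_f(\DHa_{[t,t']})\subseteq\DHa_{[t,T_ft']}$. The map $\alpha_f$ is bijective on $\DHa_{\le0}$ and on $\DHa_{\ge1}$, and injective on $\DHa_{(0,1)}$.

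$(3)$ For $x\in\DHa_{<1}$, the element $\alpha_f(x)$ lies in the subalgebra generated by $x$ and $\DHa_{\{1\}}$.

$(4)$ If $X$ is a vector bundle of rank $h$, then $\int\ov{\alpha_f(u_X)}=z^{\hat X}f^{[h]}(z^e)$.
\end{lemma}
\begin{proof}
For a vector bundle $X$ of rank $h$, we have $R_mu_X=u_X$ and
\begin{equation}\label{hecke}
\alpha_m(u_X)=\sum_{j=0}^hm^jv^{-j(h-j)}\sum_{\substack{X\subseteq Y\subseteq X(p)\\ Y/X\cong S^j}}u_Y.
\end{equation}
If $X\subseteq Y\subseteq X(\ell p)$, then each summand of $Y$ receives a nonzero map from $X$ and has a nonzero map to $X(\ell p)$. This bounds its phase when $X$ is semistable. The other claims in $(1)$ are immediate from the definitions. Statement $(2)$ follows from $(1)$, \eqref{ordered} and \eqref{hecke}.

It suffices to prove $(3)$ for $\alpha_m$. We claim that $\alpha_m(x)=\Psi_mx\Psi_m^{-1}$ on $\DHa_{<1}$. For vector bundles this is \eqref{conj}. For $\HH[-1]$ it is \eqref{near} with $y=\Psi_m$, and for lower shifts it is \eqref{far}. Write $\Psi_mx\Psi_m^{-1}=\sum_Nm^ND_N(x)$, where $D_N$ raises the class by $Ne$. Each $D_N(x)$ lies in the stated subalgebra. Since $\alpha_m$ takes values in $\DHa$, the operator $D_N$ kills every homogeneous component of $x$ for large $N$. This proves $(3)$.

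The inner sum in \eqref{hecke} has $|\mathrm{Gr}(j,h)(\mathbb F_q)|$ terms, and $z^{\hat X+je}=v^{jh}z^{\hat X}z^{je}$. By the $q$-binomial theorem, $\int\ov{\alpha_m(u_X)}=z^{\hat X}\prod_{j=1}^h(1+mv^{2j-1}z^e)$. Iterating gives $(4)$.
\end{proof}

\begin{proposition}\label{laurent}
The algebra $\mathcal C_f=\{a\in\DHa_2\mid(\Psi_f^+)^{-1}*a*\Psi_f^+\in\DHa_2\}$ satisfies
$$\mathcal C_f=\HH^-*\HH_f^+=\beta(\HH_f\otimes\HH).$$
\end{proposition}
\begin{proof}
Relation \eqref{cross} with $x=\Psi_m$ reads $\Psi_m^+*(L_my)^-=(R_my)^-*\Psi_m^+$. So the conjugation in question restricts to an injective map of $\HH^-$ into itself.

Iterating \eqref{conj} gives $\Psi_f^{-1}\alpha_f(y)\Psi_f=R(y)$, where $R$ is a product of the $R_{1/m_j}$ and hence bijective. So for $x\in\HH$, we have $\Psi_f^{-1}x\Psi_f\in\HH$ if and only if $x\in\HH_f$.

Write $a=\sum y_i^-*x_i^+$ with linearly independent $y_i$. The conjugates of the $y_i^-$ are again independent, and $\DHa_2=\HH^-\otimes\HH^+$. Thus $a\in\mathcal C_f$ if and only if all $x_i$ lie in $\HH_f$.

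Finally, $\HH_f=L(\HH)$, where $L$ is a product of the $L_{1/m_j}$. Since $J$ is invertible and commutes with $L\otimes1$, it maps $\HH_f\otimes\HH$ onto itself. This gives the second equality.
\end{proof}

\section{Universally Laurent elements}
Fix a positive datum $\mathbf f$ with polygon $P$, and put $k=|\Lambda|$. For each $e\in\Lambda$, choose $g_e\in\GG$ such that $g_eS$ has class $e$.

List the points of $\wN$ above $\Lambda$ as $e_i$ $(i\in\Z)$, with increasing phases $\sigma_i$. Thus $\sigma_{i+k}=\sigma_i+2$. If $e_i$ lies above $e$, write $f_i,\ell_i,a_i$ for $f_e,\ell_e,a_e$. Let $g_i$ be the element $g_e\Sigma^{2n}$ which takes $S$ to phase $\sigma_i$, and put
$$\alpha_i=g_i\alpha_{f_i}g_i^{-1},\qquad T_i=g_iT_{f_i}g_i^{-1}.$$
Lemma \ref{props} applies to $\alpha_i$, with the phases $0$ and $1$ replaced by $\sigma_i-1$ and $\sigma_i$.

\begin{definition}
The \emph{monodromy} of $\mathbf f$ is the monomial automorphism
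$$G=(T_{k-1}\cdots T_1T_0)^{-1}\Sigma^2.$$
The algebra of \emph{universally Laurent elements} is $\mathcal U(\mathbf f)=\bigcap_{e\in\Lambda}g_e(\mathcal C_{f_e})\subseteq\DHa_2$.
\end{definition}

\begin{theorem}\label{main}
The monodromy $G$ is expanding, and there is an algebra isomorphism
$$\ov\Phi:\DHa_G\longrightarrow\mathcal U(\mathbf f).$$
\end{theorem}

The map $\ov\Phi$ will be induced by the infinite product of all the $\alpha_i$. We control this product by a sequence of gauges.

Lift the boundary of $P$ to $\wN$. Let $P_i$ be the lifted edge on $\lr{x,e_i}=a_i$ whose phases lie in $(\sigma_i-1,\sigma_i)$. It runs in the direction $e_i$ from a phase $t_i$ to the phase $t_{i+1}$. Remove a piece of lattice length $\ell_ia_i$ from its upper end, and call the rest $P_i'$. By positivity, $P_i'$ has positive length. It runs from $t_i$ to $t_i'=T_i^{-1}t_{i+1}$.

For $j\in\Z$, let $\Gamma_j$ be the polygonal path with the edges
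$$P_i\quad(i<j),\qquad (T_{i-1}\cdots T_j)^{-1}P_i'\quad(i\ge j).$$
The map $T_i^{-1}$ slides the line of $P_i$ along itself by $-\ell_ia_ie_i$. So consecutive edges meet, and every corner of $\Gamma_j$ is the image of a corner of $P$ under $SL_2(\Z)$. On the phases that it covers, $\Gamma_j$ is therefore the unit level set of a homogeneous, locally convex function $\|\cdot\|_j$. For $i\ge0$, the map $G$ takes the $i$-th edge of $\Gamma_0$ to the $(i+k)$-th.

\begin{lemma}\label{expanding}
The monodromy is expanding. Hence each $\|\cdot\|_j$ is a gauge on all of $\wN$.
\end{lemma}
\begin{proof}
Let $\xi$ be the vertex of $\Gamma_0$ of phase $t_0$. Then $G\xi$ and $G^2\xi$ are later vertices, so $Gt_0>t_0$. It suffices to show that $G$ fixes no phase.

Suppose that it does. Then its matrix has a positive eigenvalue, so $\tr G\ge2$. The set of fixed phases is stable under $t\mapsto t+1$. Hence $\xi$, $G\xi$ and $G^2\xi$ lie in an open interval of phases of length at most $1$. The function $\|\cdot\|_0$ is convex on the cone spanned by $\xi$ and $G^2\xi$, and has a corner at $G\xi$. So $\|\xi+G^2\xi\|_0<2$. But $\xi+G^2\xi=(\tr G)\,G\xi$ by the Cayley--Hamilton theorem, a contradiction.
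\end{proof}

Write $\ord_j$ for the order attached to $\|\cdot\|_j$. From now on, $\ord$ refers to the gauge $\|x\|=\max_e\lr{x,e}/a_e$ of $P$. The two agree on $\DHa_{<t_j}$.

\begin{lemma}\label{wave}
For $x\in\DHa$, the element
$$\Phi(x)=\alpha_{nk-1}\cdots\alpha_{-n'k}\,(T_{-1}\cdots T_{-n'k})^{-1}(x)$$
is independent of $n,n'\gg0$. The map $\Phi$ is an algebra endomorphism with $\Phi G=\Sigma^2\Phi$. So it induces a homomorphism $\ov\Phi:\DHa_G\to\DHa_2$.
\end{lemma}
\begin{proof}
Put $W=\Sigma^{-2}\alpha_{k-1}\cdots\alpha_0$. Since $\alpha_{i+k}=\Sigma^2\alpha_i\Sigma^{-2}$, and likewise for $T_i$, the element in question is $\Sigma^{2n}W^{n+n'}G^{n'}(x)$. By Lemma \ref{props},
$$W=G^{-1}\text{ on }\DHa_{>\sigma_{k-1}},\quad W=\Sigma^{-2}\text{ on }\DHa_{<\sigma_0-1},\quad W(\DHa_{\le t})\subseteq\DHa_{\le G^{-1}t}.$$
As $G$ is expanding, the first property shows that $W^{n'}G^{n'}(x)$ is eventually constant. The other two give the same for $n$. The remaining claims follow from the formula.
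\end{proof}

By Proposition \ref{basis}, we may identify $\DHa_G$ with $\DHa_{(t_0,Gt_0]}$, and $\DHa_2$ with
$$\DHa_{(t_0,t_0+2]}=V_0\otimes\cdots\otimes V_{k-1},\qquad V_i=\DHa_{(t_i,t_{i+1})}.$$
Here we use that no semistable object has phase $t_i$. The \emph{leading part} of a nonzero element of $\DHa_2$ is its component of largest order. Put $V_i'=\alpha_i(\DHa_{(t_i,t_i')})\subseteq V_i$.

\begin{lemma}\label{leading}
The map $\ov\Phi$ is injective. The leading parts of the nonzero elements of its image are exactly the nonzero homogeneous elements of $V_0'\otimes\cdots\otimes V_{k-1}'$.
\end{lemma}
\begin{proof}
We first consider a single $\alpha_j$. Let $X$ be semistable with lifted class $x$ and phase $t$, and put $d=\|x\|_j$. We claim that $\ord_{j+1}\alpha_j(u_X)\le d$, and that the component of order $d$ is
\begin{equation}\label{cases}
\begin{cases}u_X&\text{if }t<t_j,\\ \alpha_j(u_X)&\text{if }t_j<t<t_j',\\ T_j(u_X)&\text{if }t>t_j'.\end{cases}
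\end{equation}
By construction, $\|x\|_{j+1}=d$ in the first two cases, and $\|T_jx\|_{j+1}=d$ in the last two. If $t\notin(\sigma_j-1,\sigma_j)$, the claim follows at once from Lemma \ref{props}(1).

Let $t\in(\sigma_j-1,\sigma_j)$, and let $u_Y$ occur in $\alpha_j(u_X)$. By the same lemma, the summands of $Y$ have classes $\lambda_cy_c$ with $y_c$ on the segment $[x,T_jx]$ and $\lambda_c>0$. Pairing with $e_j$ gives $\sum\lambda_c=1$.

On the line $x+\R e_j$, the function $\|\cdot\|_{j+1}$ is convex. It is constant on the part inside the cone over $P_j$, strictly decreasing before that part, and strictly increasing after it. By positivity, that part is longer than $[x,T_jx]$. So on $[x,T_jx]$ the function has maximum $d$. This is attained only at $x$ in the first case, everywhere in the second, and only at $T_jx$ in the third. The claim follows.

By \eqref{ordered} and Lemma \ref{order}, we get $\ord_{j+1}\alpha_j(y)\le\ord_jy$ for every $y\in\DHa$. Moreover, \eqref{cases} extends to homogeneous elements with phases in one of the three ranges.

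The space $\DHa_{(t_0,Gt_0]}$ is the ordered tensor product of the spaces $(T_{i-1}\cdots T_0)^{-1}\DHa_{(t_i,t_i')}$ for $0\le i<k$. Let $x_i$ be a homogeneous element of the $i$-th factor, and follow it through the product defining $\Phi$. Modulo terms of lower order, $\alpha_j$ acts as $T_j$ for $j<i$, and as the identity for $j>i$. Therefore
\begin{equation}\label{top}
\Phi(x_0\cdots x_{k-1})=\prod_{i=0}^{k-1}\alpha_i(T_{i-1}\cdots T_0\,x_i)+\text{terms of lower order}.
\end{equation}
The first term is homogeneous of order $\sum\ord_0x_i$. The projection $\pi_{t_0}$ fixes it and does not raise the order of the others. By Lemma \ref{props}(2), the first term defines a linear bijection from $\DHa_{(t_0,Gt_0]}$ onto $V_0'\otimes\cdots\otimes V_{k-1}'$. Both assertions follow.
\end{proof}

\begin{lemma}\label{contain}
The image of $\ov\Phi$ lies in $\mathcal U(\mathbf f)$.
\end{lemma}
\begin{proof}
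First we show that $\alpha_{j'}$ preserves $\alpha_j(\DHa)$ for $j'>j$. By Lemma \ref{props}(2), the algebra $\alpha_j(\DHa)$ is generated by $\DHa_{\ge\sigma_j}$ and by elements $x\in\DHa_{<\sigma_j}$. The map $\alpha_{j'}$ preserves $\DHa_{\ge\sigma_j}$. By Lemma \ref{props}(3), $\alpha_{j'}(x)$ lies in the algebra generated by $x$ and $\DHa_{\{\sigma_{j'}\}}$, hence in $\alpha_j(\DHa)$. It follows that $\Phi(\DHa)\subseteq\alpha_j(\DHa)$ for every $j$.

Fix $i$ and put $B=g_i^{-1}\big(\bigcap_{j\in i+k\Z}\alpha_j(\DHa)\big)$. This is a $\Sigma^2$-stable subalgebra of $\DHa$ containing $g_i^{-1}\Phi(\DHa)$. We have $\alpha_{f_i}(\DHa)=\DHa_{\le0}\otimes\HH_{f_i}\otimes\DHa_{>1}$. So $B$ is the ordered tensor product of the spaces $\HH_{f_i}[2n]$ and $\HH[2n+1]$, for $n\in\Z$.

The rotations $\rho_{2n,2n+2}$ for $\Sigma^2$ therefore send elements of $B$ to elements of $B$. Hence the image of $B$ in $\DHa_2$ is $\beta(\HH_{f_i}\otimes\HH)$. This is $\mathcal C_{f_i}$ by Proposition \ref{laurent}.
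\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{expanding}--\ref{contain}, only surjectivity remains.

Fix $0\le i<k$. Let $\mathbf f^{(i)}$ be the datum which keeps $f_i$ and replaces all other polynomials by $1$. It is positive with the same polygon. Let $\Phi^{(i)}$ be its endomorphism. Every factor in the definition of $\Phi^{(i)}$ preserves $g_i(\HH)$ and $g_i(\HH[1])$. On $g_i(\HH[1])$, all factors are bijective. On $g_i(\HH)$, the factors before $\alpha_i$ are bijective and those after it are the identity.

So the image of $\ov{\Phi^{(i)}}$ contains $g_i(\HH^-)$ and $g_i(\HH_{f_i}^+)$. By Proposition \ref{laurent}, it contains $g_i(\mathcal C_{f_i})$. Lemma \ref{leading} for $\mathbf f^{(i)}$ now shows that the leading part of any nonzero element of $g_i(\mathcal C_{f_i})$ lies in
$$V_0\otimes\cdots\otimes V_{i-1}\otimes V_i'\otimes V_{i+1}\otimes\cdots\otimes V_{k-1}.$$

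Let $0\ne a\in\mathcal U(\mathbf f)$. Its leading part lies in all these spaces, hence in $V_0'\otimes\cdots\otimes V_{k-1}'$. By Lemma \ref{leading}, some $\ov\Phi(x)$ has the same leading part. By Lemma \ref{contain}, $a-\ov\Phi(x)$ lies in $\mathcal U(\mathbf f)$, and it is zero or has smaller order. All orders belong to the discrete set $\sum_e\Z_{\ge0}\,a_e^{-1}$, so induction finishes the proof.
\end{proof}

\begin{corollary}\label{params}
Suppose that $G$ fixes no nonzero vector of $\Z^2$, and let $g\in\GG$ be its underlying autoequivalence. Then $\mathcal U(\mathbf f)\cong\DHa_g$. In particular, up to isomorphism, $\mathcal U(\mathbf f)$ depends on the polynomials $f_e$ only through their degrees.
\end{corollary}
\begin{proof}
The element $g$ depends only on the $g_e$ and the $\ell_e$. Write $G(u_X)=\kappa(\hat X)u_{gX}$. Since $g-1$ is injective on $\Z^2$, there is a character $\lambda$ with $\kappa=\lambda\circ(g-1)$. The automorphism $u_X\mapsto\lambda(\hat X)u_X$ conjugates $g$ into $G$.
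\end{proof}

\section{Relations with quantized log Calabi--Yau surfaces}
We keep the notation of Section 5. For a semistable object $X$, put $\vartheta_X=\int\ov\Phi(\ov{u_X})$.

\begin{theorem}\label{onto}
For every positive datum $\mathbf f$, the homomorphism $\int\ov\Phi:\DHa_G\to\mathbb T_v$ has image $\OO_v(\mathbf f)$. Choose one semistable object $X$ for each $G$-orbit of lattice points of $\wN$. Then $1$ and the elements $\vartheta_X$ form a basis of $\OO_v(\mathbf f)$.
\end{theorem}
\begin{proof}
Fix $e\in\Lambda$. By Propositions \ref{integral} and \ref{laurent} and Lemma \ref{props}(4), the space $\int g_e(\mathcal C_{f_e})$ is spanned by products $z^yz^xf_e^{[h]}(z^e)$ with $\lr{y,e}\le0\le h=\lr{x,e}$. Such a product is supported on a line $\lr{\cdot,e}=h'$ with $h'\le h$. If $h'>0$, then $f_e^{[h']}$ divides $f_e^{[h]}$. So by Lemma \ref{contain}, the image lies in $\OO_v(\mathbf f)$.

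Replacing $X$ by $GX$ only rescales $\vartheta_X$, so we may take all $X$ in $\D_{(t_0,Gt_0]}$. Their classes then correspond, through $T_{i-1}\cdots T_0$, to the nonzero lattice points $x$ in the cones over $P_i'$, for $0\le i<k$. By \eqref{top}, Proposition \ref{integral} and Lemma \ref{props}(4),
\begin{equation}\label{theta}
\vartheta_X=c\,z^xf_i^{[h]}(z^{e_i})+\sum_{\|y\|<\|x\|}c_yz^y,\qquad h=\lr{x,e_i},\quad c\ne0.
\end{equation}
All exponents of the first term have gauge $\|x\|$. These first terms are linearly independent, so $1$ and the $\vartheta_X$ are independent as well.

Let $a\in\OO_v(\mathbf f)$ be nonconstant, and let $d$ be the largest gauge of its exponents. The ratios of the $a_e$ are irrational, so the exponents of gauge $d$ lie on a single edge $dP_i$. Their terms make up the whole part of $a$ on the line $\lr{x,e_i}=h$, where $h=da_i$. This part equals $b\,f_i^{[h]}(z^{e_i})$ for some $b\in\mathbb T_v$.

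The polynomial $f_i^{[h]}$ has constant term $1$ and degree $\ell_ih$, so $b$ is supported on $dP_i'$. By \eqref{theta}, subtracting a combination of the $\vartheta_X$ from $a$ lowers $d$. Induction on $d$ shows that $1$ and the $\vartheta_X$ span $\OO_v(\mathbf f)$.
\end{proof}

\begin{example}
Let $\Lambda=\{(1,0),(0,1),(-1,-1)\}$, with degrees $\ell_0,\ell_1,\ell_2\ge1$. The surface $\mathsf Y$ is $\mathbb P^2$ blown up at points of three lines. All edges of $P$ have lattice length $a_0+a_1+a_2$, so the datum is positive exactly when $\sum1/\ell_i>1$. A direct computation gives
$$\tr G=2-\ell_0\ell_1-\ell_1\ell_2-\ell_2\ell_0+\ell_0\ell_1\ell_2 .$$
This is less than $2$ in the positive case, so Corollary \ref{params} applies.

For the degrees $(2,2,2)$, we obtain affine cubic surfaces. For $(3,3,2)$, $(4,3,2)$ and $(5,3,2)$, the matrix of $G$ has order $3$, $4$ and $6$. For general points, the interior is then a del Pezzo surface of degree $3$, $2$ and $1$, respectively, with a nodal anticanonical curve removed. These are the surfaces of types $E_6$, $E_7$ and $E_8$ in \cite{EOR}. In each of the four cases, the single Hall algebra $\DHa_g$ maps onto the quantized coordinate rings of all members of the family.
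\end{example}

\begin{remark}
We do not know whether the objects $X$ can be chosen so that the $\vartheta_X$ are multiples of the quantum theta functions of \cite{Bo}.
\end{remark}

\end{document}
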